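# Converting Regression with Hidden Labels to Ordinary Regression: Mixtures and Self-Selection in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Data in economics and machine learning are often produced by one of several linear models, with no record of which model produced which observation. The conditional mean then says little about the individual models. Even for Gaussian covariates, the fastest algorithms known to us for recovering $k$ models take quasi-polynomial time in $k$ when the model is drawn at random (a mixture of linear regressions). They take exponential time when only the largest response is seen (self-selection). Here we give polynomial-time algorithms for both problems. Following the FlexCode estimator of Izbicki and Lee, we describe the conditional law through regressions of transformed responses. For suitable transformations these regressions are sums of ridge functions whose moment tensors have weights of one sign, and their directions can be found efficiently. For mixtures, the method needs no linear independence and tolerates Gaussian noise as large as any constant multiple of the separation. We show that no larger noise level is compatible with a polynomial sample size.

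## 1 Introduction

Suppose that a response $Y$ is generated from covariates $X\sim N(0,I_d)$ by one of $k$ linear models, and that we are not told which one. Can the coefficient vectors $w_1,\dots,w_k$ be recovered in time polynomial in both $d$ and $k$?

The question has two classical forms. In a *mixture of linear regressions* (Quandt and Ramsey, 1978),

$$Y=\langle w_J,X\rangle+\eta,\qquad \mathbb P(J=j)=p_j, \tag{1}$$

where $(J,\eta)$ is unobserved and independent of $X$. Under *self-selection*, which describes occupational choice and markets in disequilibrium (Roy, 1951; Fair and Jaffee, 1972),

$$Y=\max_{j\le k}Y_j,\qquad Y_j=\langle w_j,X\rangle+\eta_j, \tag{2}$$

and the maximizing index is unobserved. Ordinary regression of $Y$ is of little help. In (1), for instance, it returns the single vector $\sum_jp_jw_j$. The information lies in the shape of the conditional distribution.

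**Contribution.** We answer the question affirmatively in both models. Our starting point is the observation behind FlexCode (Izbicki and Lee, 2017): the coefficient of a conditional density along a function $\phi$ of the response is the regression of $\phi(Y)$ on $X$. We use cosines in (1) and step functions in (2), and obtain the following results.

- In (1) without noise, every vector of weight at least $\alpha$ is found to accuracy $\varepsilon$ in time polynomial in $d$, $k$, $1/\alpha$ and $\log(1/\varepsilon)$. No separation or rank condition is needed (Theorem 1).
- With Gaussian noise of level $\sigma$ and separation $\Delta$, all parameters are found in polynomial time whenever $\sigma/\Delta$ is bounded (Corollary 1). If $\sigma/\Delta\to\infty$, superpolynomially many observations are necessary (Theorem 2).
- In (2), under the standard identification condition with fixed constants, the vectors are found in time polynomial in $d$, $k$ and $1/\varepsilon$ (Theorem 3).

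**Existing Methodology.** For mixtures, low-order tensor methods (Chaganty and Liang, 2013; Yi et al., 2016) require linearly independent, well-conditioned vectors. Li and Liang (2018) remove this requirement at a cost exponential in a power of $k$. Chen et al. (2020) reduce the cost to $\exp(\tilde O(\sqrt k))$.

Diakonikolas and Kane (2020) obtain quasi-polynomial time, which is the best bound we know for parameter recovery, even without noise. With noise, they need $\Delta/\sigma$ to grow polynomially in $k$. More recently, Diakonikolas and Kane (2024) estimate the *density* of a mixture in polynomial time. Their exponent grows with the signal-to-noise ratio, so the result does not extend to small noise.

For self-selection, Cherapanamjeri et al. (2023) give an algorithm whose cost is exponential in a polynomial of $k/\varepsilon$. Gaitonde and Mossel (2024) achieve a polynomial sample size, with running time $\mathrm{poly}(d,k,1/\varepsilon)+(\log(k)/\varepsilon)^{O(k)}$. Kalavasis et al. (2025) improve the time to $\mathrm{poly}(d,k,1/\varepsilon)+k^{O(k)}$. An exponential search also appears in the initialization for max-affine regression (Ghosh et al., 2022).

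Section 2 presents the method and its sources, Section 3 states the guarantees, and Section 4 discusses their limits. The proofs are in the Appendix.

## 2 Methods

We observe i.i.d. copies of $(X,Y)$, and every empirical mean below uses fresh observations. Running times count real arithmetic operations. Gaussian draws and elementary functions have unit cost, and symmetric eigendecompositions have polynomial cost. Inner products are bilinear, and a tensor of order $2l$ is also viewed as a $d^l\times d^l$ matrix.

In model (1), the Fourier coefficients of the conditional law are

$$\mathbb E[e^{\mathrm itY}\mid X=x]=\sum_jp_j\,\mathbb E[e^{\mathrm it\eta}\mid J=j]\,e^{\mathrm it\langle w_j,x\rangle}.$$

Each is a regression function with a bounded response, and each is a sum of $k$ ridge functions.

To extract the ridge directions, let $\lambda$ be a bounded real transformed response and put $\beta(x)=\mathbb E[\lambda\mid X=x]$. Attach to each observation an independent $G\sim N(0,I_d)$, and set $Z=X+\mathrm iG$. Since $\mathbb E_Ge^{\langle h,Z\rangle}=e^{\langle h,X\rangle-\|h\|^2/2}$,

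$$\mathbb E[\lambda Z^{\otimes n}]=\nabla_h^n\,\mathbb E\beta(X+h)\big|_{h=0}. \tag{3}$$

Moreover, $\mathbb EZZ^\top=0$ and $\mathbb EZ\bar Z^\top=2I$. Wick's formula therefore gives, for every tensor $A$ of order $n$,

$$\mathbb E|\langle A,Z^{\otimes n}\rangle|^2\le 2^nn!\,\|A\|_F^2. \tag{4}$$

Now fix a centre $\mu\in\mathbb R^d$ and take $\lambda=\cos(t(Y-\langle\mu,X\rangle))$. Writing $\varphi_j(t)=\mathbb E[\cos(t\eta)\mid J=j]$, we get from (3), for $l\ge0$,

$$\mathbb E[\lambda Z^{\otimes 2l}]=(-1)^lt^{2l}\sum_jp_j\varphi_j(t)\,e^{-t^2\|w_j-\mu\|^2/2}\,(w_j-\mu)^{\otimes 2l}. \tag{5}$$

We denote the case $l=0$ by $F_t(\mu)$. The Gaussian factor in (5) acts as a window. With $t=\sqrt{2l}/\rho$, the sum emphasizes the vectors at distance about $\rho$ from $\mu$, however far away the others are. The signal-to-noise ratio is then $e^{-O(l)}$ at every scale $\rho$, as long as the noise is not much larger than $\rho$.

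### 2.1 Finding Ridge Directions

We need tensors of order about $\log k$, which are too large to store. Algorithm 1 compresses them one index at a time and then contracts them with random vectors.

> **Algorithm 1 (Directions).** *Input:* transformed responses $\lambda_1,\dots,\lambda_m$; $k$; sample size $N$; confidence $\delta$.
>
> 1. Set $U_0=1$. For $l=1,\dots,m$:
>    - Let $\hat S_l$ be the mean of $\lambda_l\operatorname{Re}(\zeta\zeta^\top)$ over $N$ observations, where $\zeta=(U_{l-1}^\top Z^{\otimes(l-1)})\otimes Z$.
>    - Let the columns of $Q_l$ be orthonormal eigenvectors for the $k$ largest eigenvalues of $\hat S_l$ (all of them, if there are fewer).
>    - Put $U_l=(U_{l-1}\otimes I_d)Q_l$.
> 2. Put $\hat T=U_m(Q_m^\top\hat S_mQ_m)U_m^\top$.
> 3. Repeat $\lceil 22^m\log(2k/\delta)\rceil$ times:
>    - Draw independent $g_1,\dots,g_{m-1}\sim N(0,I_d)$ and put $\mathbf g=g_1\otimes\dots\otimes g_{m-1}$.
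>    - Output $\pm v$, where $v$ is a top unit eigenvector of $\hat M=(\mathbf g\otimes I_d)^\top\hat T(\mathbf g\otimes I_d)$.

The matrices $U_l$ and $\hat T$ are never formed. They are applied only to product vectors, through the recursion

$$U_l^\top(v_1\otimes\dots\otimes v_l)=Q_l^\top\big(U_{l-1}^\top(v_1\otimes\dots\otimes v_{l-1})\otimes v_l\big).$$

Every stored matrix has at most $kd$ rows and columns.

### 2.2 Choice of Centres and Frequencies

For mixtures, we maintain at most $k$ centres that cover the vectors of weight at least $\alpha$, and we repeatedly halve the covering radius. Here $\theta=1/60$, and $m=O(\log(2/\alpha))$ is specified in Appendix A.3.

> **Algorithm 2 (Mixtures).** *Input:* $k$, $\alpha$, accuracy $\varepsilon$, and $R\ge\max_j\|w_j\|$.
>
> Start with $\mathcal L=\{0\}$ and $r=R$. While $r>\varepsilon$:
>
> 1. Make every point of $\mathcal L$ a candidate.
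> 2. For each $\mu\in\mathcal L$ and each $\rho\in[r/10,r]$ of the form $r(1-\theta/4)^i$, run Algorithm 1 with $\lambda_l=(-1)^l\cos\big(\sqrt{2l}\,(Y-\langle\mu,X\rangle)/\rho\big)$. For each output $v$, add the candidate $\mu+\rho v$.
> 3. Estimate $F_t$ at every candidate, with $t^2=70\log(4/\alpha)/r^2$.
> 4. Scan the candidates in decreasing order of this estimate. Keep a candidate if it is farther than $2r/5$ from all those kept so far, and stop once $k$ are kept.
> 5. Let $\mathcal L$ be the kept set, and halve $r$.
>
> Return $\mathcal L$.

### 2.3 Extension to Self-Selection

In model (2), the regression of $\mathbf 1\{Y>\tau\}$ is close to a sum of ridge functions when $\tau$ is large, because two of the $Y_j$ rarely exceed $\tau$ together. The longest vectors dominate this sum, so we subtract them as they are found.

Given estimates $\hat w_i$ for $i\in\mathcal K$ and an independent simulated copy $\eta'$ of the noise, put

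$$\lambda=\mathbf 1\{Y>\tau\}-\mathbf 1\Big\{\max_{i\in\mathcal K}(\langle\hat w_i,X\rangle+\eta_i')>\tau\Big\}. \tag{6}$$

Starting from $\mathcal K=\emptyset$, we repeat three steps $k$ times.

1. Run Algorithm 1 with $\lambda_1=\dots=\lambda_m=\lambda$.
2. Select the output $v$ that maximizes the empirical mean of $\lambda\operatorname{Re}\langle v,Z\rangle^{2m+1}$.
3. Take the empirical mean of $Y(X-Lv)e^{L\langle v,X\rangle-L^2/2}$ as the estimate of a new vector.

The parameters $m$, $\tau$ and $L$ are set in Appendix A.6.

### 2.4 Connection to Other Methods

**Transformed responses.** Izbicki and Lee (2017) assemble their coefficient regressions into a density estimate, whereas we decompose them. Response transformations are also used in sufficient dimension reduction (Li, 1991; Zhu and Zeng, 2006). Chen et al. (2020) use the Fourier transform of mixture residuals to measure the distance to the nearest component.

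**Implicit tensors.** Step 1 of Algorithm 1 is the iterated projection of Liu and Li (2022) and Diakonikolas and Kane (2024), a form of tensor-train compression (Oseledets, 2011). Step 3 adapts the reweighting by squared Gaussian linear forms of Barak et al. (2015). Refining a cover over several scales follows Diakonikolas and Kane (2020). Our last step for self-selection is a smooth version of the conditioning used by Gaitonde and Mossel (2024).

What is new is the use of the responses in (5) and (6) as inputs to these tools. They keep the tensor order logarithmic at every signal-to-noise ratio, and they expose components that other components would mask.

## 3 Theory

We first isolate the property of the transformed responses that Algorithm 1 needs.

**Assumption 1 (Ridge structure).** We have $|\lambda_l|\le1$. There are unit vectors $u_1,\dots,u_k$ and constants $\kappa_l>0$ such that, for $1\le l\le m$,

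$$\kappa_l\,\mathbb E[\lambda_lZ^{\otimes2l}]=\sum_ja_{j,l}\,u_j^{\otimes2l}+E_l,$$

where

$$a_{j,l}\ge a_{j,m}\ge0,\qquad \sum_ja_{j,m}\le1,\qquad \|E_l\|_F\le\frac{3^{-m}}{2k},\qquad 4^l(2l)!\,\kappa_l^2\le V.$$

Only the bound $V$ has to be known. Write $T=\sum_ja_{j,m}u_j^{\otimes2m}$, and let $\|\cdot\|_1$ be the trace norm. We analyse the two halves of Algorithm 1 separately.

**Lemma 1 (Compression Bound).** *Under Assumption 1, if $N\ge8mk^4d^29^mV/\delta$, then with probability at least $1-\delta/2$,*

$$\|\kappa_m\hat T-T\|_1\le4\sqrt{m\,3^{-m}}.$$

**Lemma 2 (Rounding Bound).** *For each $\theta\in(0,1/10]$ there is $m_0(\theta)$ with the following property. If $m\ge m_0(\theta)$ and the conclusion of Lemma 1 holds, then, with probability at least $1-\delta/2$, every $u_j$ with $a_{j,m}\ge e^{-\theta^2m/2}$ is within $5\theta$ of an output of Algorithm 1.*

For mixtures, the noise enters only through the functions $\varphi_j$.

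**Assumption 2 (Noise).** There are a known $\varphi_0>0$ and a possibly unknown function $\varphi\ge\varphi_0$ such that $\varphi/2\le\varphi_j\le\varphi$ on $[0,t_{\max}]$ for every $j$.

This covers the following cases.

- **(E1)** There is no noise. Then $\varphi_0=1$ for every $t_{\max}$.
- **(E2)** The noise is centred Gaussian with a common unknown variance at most $\sigma^2$. Then $\varphi_0=e^{-\sigma^2t_{\max}^2/2}$.
- **(E3)** Each component has its own unknown noise law, with $\mathbb E[\eta^2\mid J]\le\sigma^2$. Then $\varphi_0=1$ for $t_{\max}\le1/\sigma$, because $\cos u\ge1-u^2/2$.

We can now state the main theorem.

**Theorem 1.** *There is an absolute constant $K$ with the following property. Let $0<\varepsilon<R$ and $0<\alpha\le1$. Suppose that model (1) satisfies $\|w_j\|\le R$ and Assumption 2 with $t_{\max}=K\sqrt{\log(2/\alpha)}/\varepsilon$. Then Algorithm 2 uses time and sample size*

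$$\mathrm{poly}\big(d,\,k,\,1/\alpha,\,1/\varphi_0,\,1/\delta,\,\log(2R/\varepsilon)\big).$$

*It returns at most $k$ vectors. With probability at least $1-\delta$, every $w_j$ with $p_j\ge\alpha$ is within $\varepsilon$ of one of them.*

Thus polynomial time suffices for any accuracy in (E1), for any fixed multiple of $\sigma$ in (E2), and for accuracy $K\sigma\sqrt{\log(2/\alpha)}$ in (E3). Separated components can be located more precisely.

**Corollary 1.** *In case (E2), suppose that $p_j\ge\alpha$ and $\|w_j\|\le R$ for all $j$, and that $\|w_i-w_j\|\ge\Delta$ for $i\ne j$. For $\varepsilon\in(0,1)$, one can compute estimates such that, with probability at least $1-\delta$ and after relabelling,*

$$\|\hat w_j-w_j\|\le\varepsilon\Delta,\qquad|\hat p_j-p_j|\le\varepsilon\qquad\text{for all }j.$$

*The time and sample size are*

$$\mathrm{poly}\big(d,1/\delta,\log(8R/\Delta)\big)\cdot\big(2/(\alpha\varepsilon)\big)^{O(1+\sigma^2/\Delta^2)}.$$

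The exponent has to grow with $\sigma/\Delta$. The following bound uses moment matching, in the spirit of Regev and Vijayaraghavan (2017).

**Theorem 2.** *Let $k$ be a sufficiently large power of two, $d=2\log_2k$ and $\sigma\ge4\Delta$. Consider $\Delta$-separated mixtures with equal weights, $\|w_j\|\le2\Delta$ and $N(0,\sigma^2)$ noise. Any estimator that, for every such mixture, recovers all vectors to within $\Delta/2$ with probability $2/3$ needs at least*

$$\tfrac14\,k^{\frac15\log_2(\sigma/2\Delta)}$$

*observations.*

For self-selection we use the identification condition of Cherapanamjeri et al. (2023).

**Assumption 3 (Self-selection).** We have $k\ge2$ and $\|w_j\|\le B$, and

$$|\langle w_i,w_j\rangle|+\Delta\le\|w_j\|^2\qquad\text{for all }i\ne j.$$

The noise is $\eta_j=\sigma_1\xi_j+\sigma_2\xi_0$, where $\xi_0,\dots,\xi_k$ are standard normal, independent of each other and of $X$. The constants $\sigma_1,\sigma_2\in[0,1]$ are known.

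The choice $(\sigma_1,\sigma_2)=(1,0)$ is the usual self-selection model. The choice $\sigma_1=0$ is max-linear regression.

**Theorem 3.** *Under Assumption 3, for $\varepsilon\in(0,1)$, the procedure of Section 2.3 recovers all $w_j$ to within $\varepsilon$, up to relabelling, with probability at least $1-\delta$. Its time and sample size are $\mathrm{poly}(d,1/\delta)\,(k/\varepsilon)^{C}$, where $C$ depends only on $B$ and $\Delta$.*

In summary, in terms of the ratio $\sigma/\Delta$, mixtures are learnable in polynomial time exactly when they are learnable from polynomially many observations. For self-selection, the exponential search over a $k$-dimensional space is unnecessary.

## 4 Conclusions

Regressing functions of the response turns two problems with hidden labels into one problem about sums of ridge functions, and that problem can be solved in polynomial time. The transformation does most of the work. Its frequency selects the scale at which a mixture is examined, and its threshold separates the competitors under self-selection.

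Our exponents are large, so the results are statements about complexity rather than practical procedures, and we report no experiments. The analysis relies on Gaussian covariates. Theorem 3 also assumes Gaussian noise of known level, whereas Gaitonde and Mossel (2024) allow more general noise. Removing these restrictions is left open, as is fully polynomial density estimation for mixtures without separation.

# Appendix

## A Proofs

Multiplying any $\lambda_l$ by a positive constant does not change the outputs of Algorithm 1. In A.1 and A.2 we therefore absorb $\kappa_l$ into $\lambda_l$.

### A.1 Proof of Lemma 1

Put $\gamma=3^{-m}/k$, $A_l=U_{l-1}\otimes I_d$ and $\Pi_l=U_lU_l^\top$. The matrix

$$S_l=\sum_ja_{j,l}\,(A_l^\top u_j^{\otimes l})(A_l^\top u_j^{\otimes l})^\top$$

is positive semidefinite and has rank at most $k$.

Condition on the first $l-1$ steps. We have $\zeta=A_l^\top Z^{\otimes l}$, and $A_l$ has orthonormal columns. Each of the at most $(kd)^2$ entries of $\zeta\zeta^\top$ is thus the inner product of $Z^{\otimes2l}$ with a unit tensor. By (4) and Assumption 1,

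$$\mathbb E\|\hat S_l-\mathbb E\hat S_l\|_F^2\le(kd)^2V/N,\qquad\|\mathbb E\hat S_l-S_l\|_F\le\gamma/2.$$

By Markov's inequality and a union bound, with probability at least $1-\delta/2$ we have $\|\hat S_l-S_l\|_{\rm op}\le\gamma$ for all $l$. We work on this event.

By Weyl's inequality, the eigenvalues of $\hat S_l$ after the $k$-th are at most $\gamma$. The compression of $S_l$ to the orthogonal complement of the columns of $Q_l$ therefore has norm at most $2\gamma$. Its rank is at most $k$, so its trace satisfies

$$\sum_ja_{j,l}\,\|(A_lA_l^\top-\Pi_l)u_j^{\otimes l}\|^2\le2k\gamma.$$

Since $\Pi_l\preceq A_lA_l^\top=\Pi_{l-1}\otimes I_d$, Pythagoras' theorem gives

$$\|(I-\Pi_l)u_j^{\otimes l}\|^2=\|(I-\Pi_{l-1})u_j^{\otimes(l-1)}\|^2+\|(A_lA_l^\top-\Pi_l)u_j^{\otimes l}\|^2.$$

Summing over $l$ and using $a_{j,m}\le a_{j,l}$, we obtain

$$\sum_ja_{j,m}\|(I-\Pi_m)u_j^{\otimes m}\|^2\le2km\gamma.$$

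For a unit vector $\psi$ and an orthogonal projection $\Pi$, we have $\|\psi\psi^\top-\Pi\psi\psi^\top\Pi\|_1\le2\|(I-\Pi)\psi\|$. Cauchy–Schwarz and $\sum_ja_{j,m}\le1$ then give

$$\|T-\Pi_mT\Pi_m\|_1\le2\sqrt{2km\gamma}.$$

Finally, $\hat T-\Pi_mT\Pi_m=U_mQ_m^\top(\hat S_m-S_m)Q_mU_m^\top$ has trace norm at most $k\gamma$. Adding the two bounds proves the lemma. ∎

### A.2 Proof of Lemma 2

Write $a_j=a_{j,m}$, and fix an index $*$ with $a_*\ge e^{-\theta^2m/2}$. For one repetition, put $W_j=\prod_{l<m}\langle g_l,u_j\rangle^2$, so that

$$M:=(\mathbf g\otimes I_d)^\top T(\mathbf g\otimes I_d)=\sum_ja_jW_j\,u_ju_j^\top.$$

Call $j$ *near* if $\langle u_j,u_*\rangle^2\ge1-\theta^2$, and let $M_0$ be the part of this sum over near indices.

Let $\mathcal A$ be the event that $|\langle g_l,u_*\rangle|\ge2$ for all $l<m$. Its probability is at least $22^{-(m-1)}$. Given $\mathcal A$, the $g_l$ remain independent, their components orthogonal to $u_*$ remain standard Gaussian, and $W_*\ge4^{m-1}$.

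For an index $j$ that is not near,

$$\mathbb E[W_j/W_*\mid\mathcal A]\le\Big(\langle u_j,u_*\rangle^2+\tfrac14\big(1-\langle u_j,u_*\rangle^2\big)\Big)^{m-1}\le e^{-3\theta^2(m-1)/4}.$$

Next, a standard normal $\xi$ satisfies $\mathbb E[\xi^2\mid|\xi|\ge2]<6$. Hence $\mathbb E[\mathbf g\mathbf g^\top\mid\mathcal A]\preceq6^{m-1}I$. Expanding $\hat T-T$ in its eigenvectors gives

$$\mathbb E\big[\|\hat M-M\|_{\rm op}/W_*\mid\mathcal A\big]\le(3/2)^{m-1}\|\hat T-T\|_1\le4\sqrt m\,(\sqrt3/2)^m.$$

For $m\ge m_0(\theta)$, both bounds are at most $\theta^2a_*/4$. Since $\sum_ja_j\le1$, Markov's inequality shows that, with conditional probability at least $1/2$,

$$\|\hat M-M_0\|_{\rm op}\le\theta^2a_*W_*\le\theta^2\operatorname{tr}M_0.$$

In that case the top eigenvector $v$ of $\hat M$ satisfies

$$v^\top M_0v\ge u_*^\top M_0u_*-2\theta^2\operatorname{tr}M_0\ge(1-3\theta^2)\operatorname{tr}M_0.$$

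So $\langle v,u_j\rangle^2\ge1-3\theta^2$ for some near $j$. The sine of the angle between two lines is a metric, so the sine between $v$ and $u_*$ is at most $(1+\sqrt3)\theta$. Hence one of $\pm v$ is within $\sqrt2(1+\sqrt3)\theta<5\theta$ of $u_*$.

Each repetition thus succeeds for $*$ with probability at least $22^{-m}$. A union bound over at most $k$ indices finishes the proof. ∎

### A.3 Proof of Theorem 1

Take $\theta=1/60$ and

$$m=\max\{m_0(\theta),\lceil3\theta^{-2}\log(2/\alpha)\rceil\}.$$

Then $e^m$ is polynomial in $2/\alpha$. For a suitable absolute $K$, every frequency used by Algorithm 2 is at most $t_{\max}$.

Call $j$ *heavy* if $p_j\ge\alpha$. We show that if every heavy $w_j$ is within $r$ of $\mathcal L$ before a round, then it is within $r/2$ afterwards. The hypothesis holds initially.

*Assumption 1 holds in every call.* Fix $\mu$ and $\rho$, and put

$$t_l=\sqrt{2l}/\rho,\qquad\nu_j=\|w_j-\mu\|^2/\rho^2,\qquad q(\nu)=\nu e^{1-\nu}\le1.$$

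Let $u_j$ be the direction of $w_j-\mu$, chosen arbitrarily if $w_j=\mu$. By (5),

$$\frac{(e/2l)^l}{\varphi(t_l)}\,\mathbb E[\lambda_lZ^{\otimes2l}]=\sum_jp_j\,\frac{\varphi_j(t_l)}{\varphi(t_l)}\,q(\nu_j)^l\,u_j^{\otimes2l}.$$

Let $\kappa_m$ be the prefactor on the left for $l=m$, and let $\kappa_l$ be twice the prefactor for $l<m$. Then

$$\tfrac12p_jq(\nu_j)^m\le a_{j,m}\le p_jq(\nu_j)^m\le a_{j,l}\qquad(l<m).$$

Since $(2l)!\le(2l)^{2l}$, Assumption 1 holds with $E_l=0$ and $V=4(4e^2)^m/\varphi_0^2$.

*Every heavy vector has a close candidate.* Let $j$ be heavy, and choose $\mu\in\mathcal L$ within $r$ of $w_j$. If the distance is at most $r/10$, then $\mu$ itself is such a candidate. Otherwise some grid value $\rho$ satisfies

$$(1-\theta/4)\rho\le\|w_j-\mu\|\le\rho.$$

Then $1-\theta/2\le\nu_j\le1$, so $q(\nu_j)\ge e^{-\theta^2/7}$ and

$$a_{j,m}\ge\tfrac\alpha2e^{-\theta^2m/7}\ge e^{-\theta^2m/2}.$$

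By Lemmas 1 and 2, some output $v$ is within $5\theta$ of $u_j$. The candidate $\mu+\rho v$ is then within $(5\theta+\theta/4)\rho<r/10$ of $w_j$.

*Pruning preserves the cover.* Call a candidate *good* if it is within $r/10$ of a heavy vector. Call it *bad* if it is at distance at least $r/5$ from every $w_i$. By (5) with $l=0$,

$$F_t(\text{good})\ge2\varphi(t)(\alpha/4)^{1.35},\qquad F_t(\text{bad})\le\varphi(t)(\alpha/4)^{1.4}.$$

We estimate every score to within $\varphi_0(\alpha/4)^2/3$. Then all good candidates precede all bad ones in the scan.

Any set of non-bad candidates with pairwise distances above $2r/5$ has at most $k$ elements, because no two of them can be within less than $r/5$ of the same $w_i$. Suppose that a good candidate were farther than $2r/5$ from every kept point. Together with the points kept before its position, it would form such a set. Fewer than $k$ points would then have been kept before it, so it would have been kept itself, a contradiction. Every heavy $w_j$ is therefore within $r/10+2r/5=r/2$ of the new list.

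There are $\lceil\log_2(R/\varepsilon)\rceil$ rounds, each with $O(k)$ calls to Algorithm 1. Divide $\delta$ among the calls and the score estimates. Lemma 1 and Chebyshev's inequality give the stated cost. ∎

### A.4 Proof of Corollary 1

Apply Theorem 1 with accuracy $\Delta/4$, noting that $k\le1/\alpha$. By separation, the list consists of exactly one point $\mu_j$ within $\Delta/4$ of each $w_j$.

Put $\gamma=(\alpha\varepsilon)^2/100$ and $t^2=4\log(1/\gamma)/\Delta^2$. Fix $j$, and write $\mu=\mu_j$ and $\omega_i=p_ie^{-t^2\|w_i-\mu\|^2/2}$. By (3) with $n=0$ and $n=1$,

$$\bar w:=\mu+\frac{\mathbb E[X\sin(t(Y-\langle\mu,X\rangle))]}{t\,F_t(\mu)}=\frac{\sum_i\omega_iw_i}{\sum_i\omega_i}.$$

If $D=\|w_i-w_j\|\ge\Delta$, then $\|w_i-\mu\|^2-\|w_j-\mu\|^2\ge D^2/2$. Hence

$$\|\bar w-w_j\|\le\alpha^{-1}\sup_{D\ge\Delta}De^{-t^2D^2/4}=\gamma\Delta/\alpha.$$

The denominator satisfies $F_t(\mu)\ge\alpha\gamma^{2\sigma^2/\Delta^2+1/8}$. Replacing both expectations by empirical means therefore yields, at the stated cost, an estimate with

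$$\|\hat w_j-w_j\|\le2\gamma\Delta/\alpha\le\varepsilon\Delta.$$

For the weights, let $\varphi$ be the common characteristic function of the noise. In $F_t(\hat w_j)/\varphi(t)$, the $j$-th term lies between $(1-\varepsilon/20)p_j$ and $p_j$. The other terms sum to at most $\gamma\le\varepsilon p_j/20$. Estimate each $F_t(\hat w_j)$ with relative error $\varepsilon/20$, and normalize the estimates to sum to one. The unknown factor $\varphi(t)$ cancels, and $|\hat p_j-p_j|\le\varepsilon$. ∎

### A.5 Proof of Theorem 2

Choose a uniformly random subspace $\mathcal C_0\subset\mathbb F_2^d$ of dimension $d/2$, and a uniformly random subspace $\mathcal C\supset\mathcal C_0$ of dimension $d/2+1$. A fixed nonzero word lies in $\mathcal C\cup\mathcal C_0^\perp$ with probability at most $3\cdot2^{-d/2}$. There are at most $2^{0.47d}$ words of weight at most $d/10$. For large $d$ we can therefore fix $\mathcal C_0$ and $\mathcal C$ so that all nonzero words of $\mathcal C$ and of $\mathcal C_0^\perp$ have weight above $d/10$.

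Map a word $c$ to the unit vector $u=d^{-1/2}((-1)^{c_i})_{i\le d}$, and put $w=2\Delta u$. The two cosets of $\mathcal C_0$ in $\mathcal C$ define two equally weighted mixtures with $k$ components. All $2k$ vectors are more than $\Delta$ apart. An estimator with the stated accuracy thus distinguishes the two mixtures.

By the condition on $\mathcal C_0^\perp$, the two cosets have the same moments $\mathbb Eu^{\otimes l}$ for all $l\le d/10$. Put $s^2=4\Delta^2+\sigma^2$ and $\vartheta=2\Delta/s\le2\Delta/\sigma\le1/2$. By Mehler's formula, the density of one component with respect to $N(0,I_d)\otimes N(0,s^2)$ is

$$\sum_{l\ge0}\vartheta^lh_l(\langle u,x\rangle)\,h_l(y/s),$$

where $h_l$ are the orthonormal Hermite polynomials. Since $\mathbb E[h_l(\langle u,X\rangle)h_l(\langle u',X\rangle)]=\langle u,u'\rangle^l$, the two mixture densities satisfy

$$\|f_0-f_1\|_2^2=\sum_l\vartheta^{2l}\,\|\mathbb E_0u^{\otimes l}-\mathbb E_1u^{\otimes l}\|_F^2\le\tfrac{16}3\,\vartheta^{d/5}.$$

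The total variation distance between samples of size $N$ is thus at most $(2/\sqrt3)N\vartheta^{d/10}$. It must be at least $1/3$. Since $d/10=\frac15\log_2k$, the claim follows. ∎

### A.6 Proof of Theorem 3

In this proof, $c$ and $C$ are positive constants that depend only on $B$ and $\Delta$ and may change from line to line. Put

$$u_j=w_j/\|w_j\|,\qquad s_j^2=\operatorname{Var}Y_j,\qquad\theta=\Delta/(28B^2).$$

Assumption 3 implies

$$\Delta\le\|w_j\|^2\le s_j^2\le B^2+2,\qquad|\langle u_i,u_j\rangle|\le1-28\theta\quad(i\ne j).$$

We take $m=\lceil C_1\log(2k)\rceil$ and $\tau^2=C_2m$, with $C_1$ and $C_2$ sufficiently large. The constants $c$ and $C$ do not depend on these choices.

*Step 1: a rough direction gives an accurate vector.* Suppose that $v$ is a unit vector with $\|v-u_j\|\le7\theta$. For $i\ne j$,

$$\langle w_j-w_i,v\rangle\ge\Delta/B-14B\theta=\Delta/(2B).$$

Let $\mathbb P_L$ be the law under which $X\sim N(Lv,I_d)$. Since $\operatorname{Var}(Y_i-Y_j)\le4B^2+2$, we have $\mathbb P_L(Y_i\ge Y_j)\le e^{-cL^2}$. A change of measure and Gaussian integration by parts give

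$$\mathbb E\big[Y(X-Lv)e^{L\langle v,X\rangle-L^2/2}\big]=\sum_i\mathbb P_L(Y=Y_i)\,w_i.$$

This vector is within $2Bke^{-cL^2}$ of $w_j$. By Hölder's inequality, the integrand has second moment at most $Ckd\,e^{CL^2}$. Taking $L^2=C\log(2k/\varepsilon_1)$, we estimate $w_j$ to any accuracy $\varepsilon_1<1$ at cost $\mathrm{poly}(d,1/\delta)(k/\varepsilon_1)^C$.

We use $\varepsilon_1=\min\{\varepsilon,e^{-C\tau^2}\}$, which is at least $(\varepsilon/k)^{O(1)}$. Assume inductively that the vectors indexed by $\mathcal K$ are known to this accuracy. Let $\mathcal U\ne\emptyset$ contain the remaining indices. It suffices to show that the selected $v$ is within $7\theta$ of some $u_j$ with $j\in\mathcal U$.

*Step 2: the regression is nearly a sum of ridge functions.* The regression function of (6) is unchanged if we replace $\eta'$ by $\eta$. After this replacement, write $\hat Y_i=\langle\hat w_i,X\rangle+\eta_i$ and

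$$\lambda=\sum_{j\in\mathcal U}\mathbf 1\{Y_j>\tau\}+\mathcal R.$$

The remainder satisfies

$$|\mathcal R|\le\sum_{j\in\mathcal U}\sum_{i\ne j}\mathbf 1\{Y_j>\tau,\,Y_i>\tau\}+\sum_{i\in\mathcal K}\big|\mathbf 1\{Y_i>\tau\}-\mathbf 1\{\hat Y_i>\tau\}\big|. \tag{7}$$

Let $s_*=\max_{j\in\mathcal U}s_j$ and $\phi_*=e^{-\tau^2/(2s_*^2)}$. For $j\in\mathcal U$ and $i\ne j$, we have $s_j^2-\operatorname{Cov}(Y_i,Y_j)\ge\Delta$. With $\gamma=\Delta/(4B^2+2)$, it follows that

$$\operatorname{Var}\big((1-\gamma)Y_j+\gamma Y_i\big)\le s_*^2-\gamma\Delta.$$

If both $Y_j$ and $Y_i$ exceed $\tau$, so does this convex combination. Each event in the first sum of (7) thus has probability at most

$$P_0:=\phi_*e^{-c\tau^2},\qquad\text{where }P_0\ge e^{-C\tau^2}.$$

Each event in the second sum requires $|Y_i-\tau|\le\sqrt{\varepsilon_1}$ or $|Y_i-\hat Y_i|>\sqrt{\varepsilon_1}$. Its probability is at most $C\sqrt{\varepsilon_1}\le P_0$.

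We now use Gaussian hypercontractivity (Janson, 1997, Chapter 5): a polynomial $P$ of degree $n$ in a standard Gaussian vector satisfies $\|P\|_q\le(q-1)^{n/2}\|P\|_2$ for $q\ge2$. For a unit tensor $A$, the Hermite polynomial $\mathbb E_G\langle A,Z^{\otimes n}\rangle$ has $L^2$ norm at most $\sqrt{n!}$. Apply Hölder's inequality with $q=\tau^2/n$, together with (7). For $1\le n\le2m+1$, this gives

$$\|\mathbb E[\mathcal RZ^{\otimes n}]\|_F\le(nq)^{n/2}\cdot2k^2P_0^{1-1/q}\le2k^2(C\tau)^n\phi_*e^{-c\tau^2}. \tag{8}$$

By (3), the main terms are $\mathbb E[\mathbf 1\{Y_j>\tau\}Z^{\otimes n}]=b_{j,n}u_j^{\otimes n}$, with

$$b_{j,n}=\Big(\frac{\|w_j\|}{s_j}\Big)^n\mathrm{He}_{n-1}(\tau/s_j)\,\frac{e^{-\tau^2/(2s_j^2)}}{\sqrt{2\pi}}.$$

Here $\mathrm{He}_n$ is the monic Hermite polynomial. Its three-term recurrence shows by induction that $x/2\le\mathrm{He}_n(x)/\mathrm{He}_{n-1}(x)\le x$ for $x\ge2\sqrt n$. For large $C_2$ we therefore have $b_{j,n}>0$ and

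$$c\tau\le b_{j,n+1}/b_{j,n}\le C\tau\quad(n\le2m),\qquad H_n:=\sum_{j\in\mathcal U}b_{j,n}\ge c^n\tau^{n-1}\phi_*. \tag{9}$$

*Step 3: Assumption 1 holds.* Take $\kappa_l=(C\tau)^{2(m-l)}/H_{2m}$, with $C$ as in (9). Put $a_{j,l}=\kappa_lb_{j,2l}$ for $j\in\mathcal U$, and $a_{j,l}=0$ otherwise. Then $a_{j,l}\ge a_{j,m}$ and $\sum_ja_{j,m}=1$. By (8) and (9),

$$\|E_l\|_F\le k^2C^m\tau e^{-c\tau^2}\le3^{-m}/(2k)$$

once $C_2$ is large, because $k\le e^m$. The same bound holds for $\|\mathbb E[\mathcal RZ^{\otimes(2m+1)}]\|_F/H_{2m+1}$.

Since $(2l)!\le\tau^{4l}$, we may take $V=C^m\tau^2\phi_*^{-2}$, which is bounded by a known quantity $k^{O(1)}$. Some $j_0\in\mathcal U$ has $a_{j_0,m}\ge1/k\ge e^{-\theta^2m/2}$. By Lemmas 1 and 2, some output $v_0$ is within $5\theta$ of $u_{j_0}$.

*Step 4: the selected output is close to a new direction.* Put $\omega=(1-20\theta^2)^{2m+1}\ge3^{-m}$. By (4), (9) and Step 3, a sample of size $k^{O(1)}\mathrm{poly}(1/\delta)$ ensures that the empirical score of every output $v$, divided by $H_{2m+1}$, is within $\omega$ of

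$$\sum_{j\in\mathcal U}\frac{b_{j,2m+1}}{H_{2m+1}}\,\langle u_j,v\rangle^{2m+1}.$$

By (9), the weight of $j_0$ in this sum is at least $c/k$. We also have $\langle u_{j_0},v_0\rangle\ge1-13\theta^2$, and $|\langle u_j,v_0\rangle|\le1-23\theta$ for $j\ne j_0$. The normalized score of $v_0$ is therefore at least

$$(c/k)(1-13\theta^2)^{2m+1}-2\omega,$$

which exceeds $2\omega$ when $C_1$ is large.

On the other hand, any $v$ with $\max_{j\in\mathcal U}\langle u_j,v\rangle\le1-20\theta^2$ has normalized score at most $2\omega$. The selected output thus satisfies $\|v-u_j\|^2<40\theta^2<(7\theta)^2$ for some $j\in\mathcal U$.

Step 1 now recovers this $w_j$ to accuracy $\varepsilon_1$. That accuracy does not depend on the errors of earlier estimates, so errors do not accumulate. Repeating the argument $k$ times, with failure probability $\delta/k$ in each round, proves the theorem. ∎
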